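\documentclass[12pt]{amsart}

\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Qab}{\mathbb{Q}^{\mathrm{ab}}}
\newcommand{\Qtr}{\mathbb{Q}^{\mathrm{tr}}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
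\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Imm}{Im}

\begin{document}
\title[Decomposable Jacobians over large fields]{Completely decomposable Jacobians over cyclotomic and totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Ekedahl and Serre asked whether the genus of a curve is bounded when its Jacobian is isogenous to a product of elliptic curves. We prove that it is, for factors taken from any fixed finite list, over a large class of infinite extensions of $\Q$. The class includes the maximal cyclotomic field and the field of all totally real numbers. The bound depends neither on the degree of the field of definition nor on the degree of the isogeny. For powers of an elliptic curve over $\Q$ and totally real ground fields, it is an absolute constant.
\end{abstract}

\maketitle

\section{Introduction}

The Jacobian of a curve is called \emph{completely decomposable} when it is isogenous to a product of elliptic curves. Ekedahl and Serre \cite{ES93} raised the following questions about complex curves with this property:
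\begin{enumerate}[label=(Q\arabic*)]
\item Do they exist in every genus?
\item Is there an upper bound for their genus?
\end{enumerate}

Most of the work on these questions has gone into examples. Those of \cite{ES93} go up to genus $1297$. Many smaller genera were added later, for instance by Paulhus and Rojas \cite{PR17} and by Paulhus and Sutherland \cite{PS25}, and Auffarth \cite{Auf26} has just found a modular curve of genus $1777$ with completely decomposable Jacobian.

Upper bounds are scarcer. Over a fixed finite field the genus is bounded, by work of Tsfasman--Vl\u{a}du\c{t} and Serre \cite{Ser97}, made explicit by Elkies, Howe and Ritzenthaler \cite{EHR14}. Kukulies \cite{Kuk10} applied this to families whose Jacobian is isogenous to a power of a non-isotrivial elliptic curve. The results closest to ours are those of Chen, Lu and Zuo \cite{CLZ}, who work over number fields \emph{of bounded degree}. They bound the genus when the Jacobian is isogenous to a power of a CM elliptic curve. If the degree of the isogeny is also bounded, they treat products of CM elliptic curves, and powers of an elliptic curve of bounded height that satisfies the Sato--Tate law. Their method studies the reductions of the curve over finite fields of bounded size. It does not apply over the maximal cyclotomic field $\Qab$, whose residue fields are algebraically closed.

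\vspace{0.2cm}

Our main theorem replaces the bound on the degree of the field by a much weaker condition, and asks nothing about the degree of the isogeny. We say that an elliptic curve $E$ over $\Qbar$ is \emph{isogeny-finite} over a field $k\subseteq\Qbar$ if every finite extension of $k$ contains only finitely many $j$-invariants of elliptic curves isogenous to $E$ over $\Qbar$.

\begin{theorem}\label{main}
Let $k$ be a Galois extension of $\Q$, of finite or infinite degree, and let $E_1,\dots,E_r$ be elliptic curves over $k$ that are isogeny-finite over $k$. Then the curves over $k$ whose Jacobian is isogenous over $k$ to some product $E_1^{n_1}\times\dots\times E_r^{n_r}$ have bounded genus.
\end{theorem}

The analogous statement over $\overline{\F}_p$ is false. There are finitely many supersingular $j$-invariants, and yet the Fermat curves of degree $p^n+1$ are all supersingular. In characteristic zero the hypothesis holds for several very large fields:

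\begin{corollary}\label{cor:fields}
The conclusion of Theorem~\ref{main} holds for any elliptic curves $E_1,\dots,E_r$ over a Galois extension $k$ of $\Q$ in each of the following cases:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $k=\Qab$, or more generally $k\supseteq\Qab$ and $\Gal(k/\Qab)$ has finite exponent;
\item $k$ is the field $\Qtr$ of all totally real numbers;
\item $\Gal(k/\Q)$ is solvable of finite derived length, and no $E_s$ has CM.
\end{enumerate}
In cases \textup{(a)} and \textup{(c)}, the genus remains bounded if we allow as factors all elliptic curves over $k$ that are isogenous over $\Qbar$ to one of the $E_s$.
\end{corollary}

Case (a) covers the compositum of $\Qab$ with all number fields of degree at most $d$. For isogenies defined over the ground field, it therefore contains the genus bounds of \cite{CLZ} quoted above, and it removes their hypotheses on the degree of the isogeny and on the Sato--Tate law. In the totally real case we can also let the elliptic curve vary:

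\begin{theorem}\label{uniform}
There is an absolute constant $g_0$ with the following property. If $E$ is any elliptic curve over $\Q$, $k$ is any totally real number field, and $E^g$ is isogenous over $k$ to the Jacobian of a curve over $k$, then $g\leq g_0$.
\end{theorem}

These results do not settle (Q2). The number of isogeny classes of the factors is bounded throughout, and no elliptic curve is isogeny-finite over $\Qbar$ itself.

The proofs use no heights and never reduce the curve modulo a prime. They start from the theorem of Buser and Sarnak \cite{BS94} that a Jacobian has an unusually short period, and from its extension to many periods by Balacheff, Parlier and Sabourau \cite{BPS12}. We adapt the graph construction of \cite{BPS12} to produce \emph{pairs} of intersecting cycles whose norms have a small product. This form of the statement remains useful when the elliptic factors are close to degenerating. If the Galois group acts richly enough on the Tate modules of the factors, each such pair gives a map of degree $O(\log g)$ to an elliptic curve. We obtain at least a constant times $g/\log g$ independent maps in this way, while the Castelnuovo--Severi inequality allows only $O(\log^2g)$.

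\subsection*{Notation}
Curves are smooth, projective and geometrically connected, and $J(C)$ is the Jacobian of $C$. We regard $\Qbar$ as a subfield of $\C$ and put $G_k=\Gal(\Qbar/k)$. The $\ell$-adic Tate module of an abelian variety $A$ is $T_\ell A$. The constants implied by $O(\cdot)$ and $\ll$ in Sections~\ref{sec:pairs} and~\ref{sec:small} are absolute.

\subsection*{Use of artificial intelligence}
This article was written by an AI system. None of its arguments depends on a computer calculation.

\section{Pairs of cycles of small norm}\label{sec:pairs}

In this section and the next, $C$ is a compact Riemann surface of genus $g\geq2$. Put $\Lambda=H_1(C,\Z)$ and $H=\Lambda\otimes\R$, so that $H$ is a complex vector space and $J(C)=H/\Lambda$. Let $h$ be the Hermitian form of the principal polarization. Up to sign, its imaginary part is the intersection form $\gamma\cdot\delta$. The norm $\|\gamma\|=h(\gamma,\gamma)^{1/2}$ satisfies
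\begin{equation}\label{eq:norm}
|\gamma\cdot\delta|\leq\|\gamma\|\,\|\delta\|,\qquad \|\gamma\|=\max_{\|\omega\|=1}\Bigl|\int_\gamma\omega\Bigr|,
\end{equation}
where $\omega$ runs over the real harmonic $1$-forms and $\|\omega\|$ is the $L^2$-norm. We write $\|\omega\|_A$ for the $L^2$-norm on a subset $A\subseteq C$.

Given a complex subspace $U\subseteq H$, we write $\gamma=\gamma^U+\gamma^\perp$ according to the decomposition $H=U\oplus U^\perp$. Then
\begin{equation}\label{eq:split}
\gamma\cdot\delta=\gamma^U\cdot\delta^U+\gamma^\perp\cdot\delta^\perp.
\end{equation}
Our goal is the following statement.

\begin{proposition}\label{prop:pair}
There is an absolute constant $c_0\geq6$ such that, for every complex subspace $U\subseteq H$ with $\dim_\R U<g/(c_0\log g)$, there exist $\gamma,\delta\in\Lambda$ with
\[
\|\gamma\|\,\|\delta\|\leq c_0\log g\qquad\text{and}\qquad\gamma^\perp\cdot\delta^\perp\neq0.
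\]
\end{proposition}

\subsection{Collars}
Give $C$ its hyperbolic metric. We recall the collar theorem \cite[Theorems 4.1.1 and 4.1.6]{Bus92}. Let $\beta$ be a simple closed geodesic of length $\lambda\leq2\operatorname{arcsinh}1$, and define $w$ by $\sinh w\,\sinh(\lambda/2)=1$. The closed $w$-neighbourhood $A$ of $\beta$, called its \emph{collar}, is isometric to $[-w,w]\times\R/\Z$ with the metric $d\rho^2+\lambda^2\cosh^2\!\rho\,dt^2$. These collars are pairwise disjoint. On the complement $C_0$ of their interiors, the injectivity radius of $C$ is at least $\operatorname{arcsinh}1>3/4$.

It follows that $w>3/4$ and that each boundary circle of $A$ has length $\lambda\cosh w<3$. Moreover, $A$ is conformally a flat cylinder $[0,Y]\times\R/\Z$ of modulus $Y=(2/\lambda)\arctan(\sinh w)>1/2$. For a harmonic form $\omega$, averaging over the circles parallel to $\beta$ and applying the Cauchy--Schwarz inequality gives
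\begin{equation}\label{eq:core}
Y\Bigl(\int_\beta\omega\Bigr)^2\leq\|\omega\|_A^2.
\end{equation}
In particular $\|\beta\|^2\leq1/Y$. If $x$ is at distance at most $1/4$ from $C_0$, then $B(x,1/2)$ is an embedded disc, and the mean value inequality gives
\begin{equation}\label{eq:mean}
|\omega(x)|\ll\|\omega\|_{B(x,1/2)}.
\end{equation}

\subsection{A graph on the surface}
Choose a maximal set $V\subseteq C_0$ whose points are at mutual distance at least $1/16$ in $C$. The discs $B(v,1/32)$, $v\in V$, are embedded and disjoint. Comparing areas, we see that $|V|\ll g$ and that each point of $C$ lies in $O(1)$ of the balls $B(v,4)$.

We define a graph $\Gamma$ with vertex set $V$, together with a map $\Gamma\to C$. Loops and multiple edges are allowed.
\begin{itemize}
\item Two distinct vertices at distance at most $1/4$ are joined by a \emph{short edge}, which is the shortest geodesic between them.
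\item Each collar $[0,Y]\times\R/\Z$ gives one \emph{long edge}. It consists of the segment $[0,Y]\times\{0\}$, prolonged at each end by a geodesic of length at most $1/16$ that leads to a vertex. We call $Y$ the modulus of this edge.
\end{itemize}

\begin{lemma}\label{lem:graph}
The graph $\Gamma$ is connected, and $H_1(\Gamma,\Z)\to\Lambda$ is surjective. Let $\gamma$ be a simple cycle of $\Gamma$ with $n$ edges.
\begin{enumerate}
\item If $\gamma$ has no long edge, then $\|\gamma\|^2\ll n$.
\item Otherwise, choose a long edge of $\gamma$ of maximal modulus $Y$, and let $\beta$ be the core geodesic of its collar. Then $\|\gamma\|^2\ll nY$ and $\gamma\cdot\beta=\pm1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Any path in $C$ between two vertices is homotopic to a concatenation of paths in $C_0$ and of segments $[0,Y]\times\{0\}$, traversed in either direction. Cut the paths in $C_0$ into pieces of length at most $1/16$, and join each division point to a vertex at distance at most $1/16$. Consecutive vertices are equal or are joined by a short edge, and each resulting quadrilateral lies in an embedded disc of radius $1/2$. Hence the path is homotopic to an edge path, which proves the first assertion.

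Let $\omega$ be harmonic. For a short edge $e$ with endpoint $v$, inequality \eqref{eq:mean} gives $|\int_e\omega|\ll\|\omega\|_{B(v,4)}$. Now let $e$ be a long edge with endpoints $v,v'$, collar $A_e$ and modulus $Y_e$. Since $\omega$ is closed, we may replace the segment $[0,Y_e]\times\{0\}$ by $[0,Y_e]\times\{t\}$ together with two boundary arcs. These arcs lie in $C_0$ and have length less than $3$. Averaging over $t$, we obtain
\[
\Bigl|\int_e\omega\Bigr|\ll\sqrt{Y_e}\,\|\omega\|_{A_e}+\|\omega\|_{B(v,4)}+\|\omega\|_{B(v',4)}.
\]
We add these estimates over the edges of $\gamma$. The $n$ vertices of $\gamma$ are distinct, the balls $B(v,4)$ have bounded overlap, and the collars are disjoint. By Cauchy--Schwarz, $|\int_\gamma\omega|$ is $O(\sqrt n\,\|\omega\|)$ in case (1) and $O(\sqrt{nY}\,\|\omega\|)$ in case (2). The bounds on $\|\gamma\|$ follow from \eqref{eq:norm}.

Finally, $\beta$ is at distance $w>3/4$ from $C_0$. The only edge that meets it is therefore the long edge of its collar, which crosses it once.
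\end{proof}

\subsection{Proof of Proposition~\ref{prop:pair}}
We use the girth bound of Bollob\'as and Szemer\'edi \cite{BS02}, in the form in which it is applied in \cite[\S2]{BPS12}: a finite connected graph with $n$ edges and first Betti number $b\geq1$ has a simple cycle with at most $4n\log(1+b)/b$ edges.

Add $2g$ edges to a spanning tree of $\Gamma$ so as to obtain a subgraph $\Gamma_0$ for which $H_1(\Gamma_0,\Q)\to H_1(C,\Q)$ is an isomorphism. It has $O(g)$ edges. Choose a simple cycle in $\Gamma_0$ with as few edges as possible, and delete one of its edges. If the cycle has long edges, we delete one of maximal modulus. Do this $\lceil3g/2\rceil$ times in all. At each step the graph is connected and has first Betti number at least $g/2$, so each of the chosen cycles $\gamma_1,\gamma_2,\dots$ has $O(\log g)$ edges. They are linearly independent in $H$, because each contains an edge that belongs to none of the later ones.

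Put $d=\dim_\R U$. Since $c_0\geq6$, we have $d<g/4$. There are two cases.

Suppose first that fewer than $g/4$ of the $\gamma_j$ contain a long edge. The others span a real space of dimension greater than $5g/4$, whose projection to $U^\perp$ has dimension greater than $g$. This projection cannot be isotropic. So two cycles $\gamma_i,\gamma_j$ without long edges satisfy $\gamma_i^\perp\cdot\gamma_j^\perp\neq0$, and $\|\gamma_i\|\,\|\gamma_j\|\ll\log g$ by Lemma~\ref{lem:graph}(1).

Suppose now that at least $g/4$ of the $\gamma_j$ contain a long edge. For these $j$, let $A_j$, $Y_j$ and $\beta_j$ be the collar, modulus and core of the deleted edge. The collars $A_j$ are distinct. An orthonormal basis of $U$ corresponds to orthonormal harmonic forms $\omega_1,\dots,\omega_d$, and \eqref{eq:core} gives
\[
\sum_jY_j\|\beta_j^U\|^2=\sum_{a=1}^d\sum_jY_j\Bigl(\int_{\beta_j}\omega_a\Bigr)^2\leq\sum_{a=1}^d\sum_j\|\omega_a\|_{A_j}^2\leq d.
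\]
Hence $Y_j\|\beta_j^U\|^2\leq4d/g$ for some $j$. By Lemma~\ref{lem:graph}(2),
\[
|\gamma_j^U\cdot\beta_j^U|^2\leq\|\gamma_j\|^2\|\beta_j^U\|^2\ll\frac{d\log g}{g}<\frac1{c_0}.
\]
If $c_0$ is large enough, the left-hand side is less than $1$. As $\gamma_j\cdot\beta_j=\pm1$, equation \eqref{eq:split} then shows that $\gamma_j^\perp\cdot\beta_j^\perp\neq0$. Moreover $\|\gamma_j\|^2\|\beta_j\|^2\ll\log g$, since the factors $Y_j$ and $1/Y_j$ cancel. This proves the proposition.\qed

\section{Elliptic factors of small degree}\label{sec:small}

We call a complex line $L\subseteq H$ \emph{elliptic} if $L\cap\Lambda$ has rank two, and we let $\deg L$ be the covolume of $L\cap\Lambda$ in $L$. This is the degree of the principal polarization on the elliptic curve $L/(L\cap\Lambda)\subseteq J(C)$. Composing an Abel--Jacobi map with the dual of this inclusion gives a map of degree $\deg L$ from $C$ to an elliptic curve. The induced map on real homology has kernel $L^\perp$.

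\begin{lemma}\label{lem:cast}
The elliptic lines of degree at most $D$ span a complex subspace of $H$ of dimension at most $D^2+1$.
\end{lemma}

\begin{proof}
We may assume that there is such a line. Each one gives a subfield of $\C(C)$ of genus one and index at most $D$. Adjoining these subfields one at a time, we obtain a chain $K_1\subsetneq\dots\subsetneq K_t$ that starts with one of them and ends with their compositum. Let $g_j$ be the genus of $K_j$, and put $n_j=[\C(C):K_j]$.

Write $K_{j+1}=K_jK'$, where $K'$ is one of the genus one subfields, and put $a_j=[K_{j+1}:K_j]$ and $b=[K_{j+1}:K']$. The Castelnuovo--Severi inequality \cite[Theorem 3.11.3]{Sti09} reads
\[
g_{j+1}\leq a_jg_j+b+(a_j-1)(b-1),
\]
that is, $g_{j+1}-1\leq a_j(g_j-1)+a_jb$. Since $n_{j+1}b\leq D$, we get
\[
n_{j+1}(g_{j+1}-1)\leq n_j(g_j-1)+a_jD.
\]
The $a_j$ are at least $2$ and their product is at most $D$, so their sum is at most $D$. As $g_1=1$, it follows that $g_t\leq D^2+1$.

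Let $\pi$ be the map from $C$ to the curve with function field $K_t$. All our maps factor through $\pi$, so all our lines lie in $(\ker\pi_*)^\perp$, which has complex dimension $g_t$.
\end{proof}

For a complex elliptic curve $E$, we define a ring $R(E)$ acting on $H_1(E,\Z)$ and a number $\Delta(E)$ as follows:
\begin{itemize}
\item If $E$ has no CM, then $R(E)=\End_\Z(H_1(E,\Z))\cong M_2(\Z)$ and $\Delta(E)=1$.
\item If $E$ has CM, then $R(E)=\End(E)$ and $\Delta(E)$ is the absolute value of the discriminant of this order.
\end{itemize}
Suppose that we are given an isogeny between $J(C)$ and $E_1^{n_1}\times\dots\times E_r^{n_r}$, where the $E_s$ are pairwise non-isogenous. It identifies $\Lambda\otimes\Q$ with $\bigoplus_sH_1(E_s,\Q)^{n_s}$. We let the ring $R=\prod_sR(E_s)$ act on this space, each factor acting diagonally on the corresponding summand.

\begin{theorem}\label{thm:complex}
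In this situation, let $m$ be a positive integer with $mR\Lambda\subseteq\Lambda$, and put $\Delta=\max_s\Delta(E_s)$. Then
\[
g\ll m^4\Delta\,(\log2m\Delta)^3.
\]
\end{theorem}

\begin{proof}
Put $B=c_0\log g$ and $D=2m^2\sqrt\Delta\,B$, and let $U$ be the span of the elliptic lines of degree at most $D$. We claim that $\dim_\R U\geq g/B$. Granting this, Lemma~\ref{lem:cast} gives $g\leq2B(D^2+1)\ll m^4\Delta(\log g)^3$, and the theorem follows.

Assume that the claim fails, and take $\gamma,\delta$ as in Proposition~\ref{prop:pair}. The isotypic decomposition $H=\bigoplus_sH_s$ is orthogonal, because there are no non-zero homomorphisms between distinct isotypic factors. Every elliptic line lies in one of the $H_s$, so $U$ is the sum of the spaces $U\cap H_s$. Hence, for some $s$, the components of $\gamma$ and $\delta$ in $H_s$ satisfy
\[
\gamma_s^\perp\cdot\delta_s^\perp\neq0,\qquad\|\gamma_s\|\,\|\delta_s\|\leq B.
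\]
We will find two elliptic lines, neither contained in $U$, whose degrees have product at most $D^2$. This contradicts the definition of $U$.

If $E_s$ has CM, then $mR(E_s)\gamma_s$ is a sublattice of $\C\gamma_s\cap\Lambda$ of covolume $\frac12m^2\sqrt{\Delta(E_s)}\,\|\gamma_s\|^2$, and the same holds for $\delta_s$. So the lines $\C\gamma_s$ and $\C\delta_s$ are as required.

If $E_s$ has no CM, write $E_s=\C/(\Z+\Z\tau)$, where $\tau=x+iy$ with $|x|\leq1/2$ and $y\geq\sqrt3/2$. Put $n=n_s$. The isogeny identifies $H_s$ with $\C^n$, and its rational subspace with $\Q^n+\tau\Q^n$.

We first check that $h$ is real on $\Q^n$. For $v,w\in\Q^n$ put $b=\Imm h(v,w)$. The numbers
\[
b,\qquad\Imm\bigl(h(\tau v,w)+h(v,\tau w)\bigr)=2xb,\qquad\Imm h(\tau v,\tau w)=|\tau|^2b
\]
are rational. Since $\tau$ is not quadratic over $\Q$, this forces $b=0$. Moreover, as $\End(E_s)=\Z$, the elliptic lines of $H_s$ are exactly the lines $\C v$ with $0\neq v\in\Q^n$. Therefore $U\cap H_s$ is spanned by real vectors, and the projection $v\mapsto v^\perp$ preserves $\R^n$.

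Write $\gamma_s=v+\tau v'$ and $\delta_s=w+\tau w'$ with $v,v',w,w'\in\Q^n$. Then
\[
0\neq\gamma_s^\perp\cdot\delta_s^\perp=\pm y\,\bigl(h({v'}^\perp,w^\perp)-h(v^\perp,{w'}^\perp)\bigr).
\]
After interchanging $\gamma$ and $\delta$ if necessary, we may assume that $v'\notin U$ and $w\notin U$. From $\|v+\tau v'\|^2=\|v+xv'\|^2+y^2\|v'\|^2$ and the same formula for $\delta_s$, we obtain
\[
\|v'\|\leq\|\gamma_s\|/y,\qquad\|w\|\leq2\|\delta_s\|.
\]
Applying $m$ times the matrix units of $R(E_s)$ to $\gamma$ and $\delta$ shows that $\Lambda$ contains $mv'$, $m\tau v'$, $mw$ and $m\tau w$. Consequently
\[
\deg(\C v')\deg(\C w)\leq m^2y\|v'\|^2\cdot m^2y\|w\|^2\leq4m^4B^2\leq D^2.\qedhere
\]
\end{proof}

\begin{remark}
The hypothesis holds if there is an isogeny $J(C)\to\prod_sE_s^{n_s}$ whose kernel is killed by $m$. The bound is independent of $r$ and of the $j$-invariants of the non-CM factors, because $y$ cancels in the last display. This cancellation is the reason for working with pairs of cycles, and it is what makes the constant in Theorem~\ref{uniform} absolute.
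\end{remark}

\section{Analyzing the Galois action}\label{sec:galois}

Let $E_1,\dots,E_r$ be elliptic curves over a field $k\subseteq\Qbar$, pairwise non-isogenous over $\Qbar$, and put $R_\ell=R\otimes\Z_\ell$. Let $\cA_\ell$ be the $\Z_\ell$-span of the image of $G_k$ in $\prod_s\End(T_\ell E_s)$.

\begin{lemma}\label{lem:reduction}
Suppose that $mR_\ell\subseteq\cA_\ell$ for every prime $\ell$. If $C$ is a curve over $k$ whose Jacobian is isogenous over $k$ to a product of powers of the $E_s$, then its genus is $O(m^4\Delta(\log2m\Delta)^3)$, with an absolute implied constant.
\end{lemma}

\begin{proof}
Since the isogeny is defined over $k$, the lattice $\Lambda\otimes\Z_\ell=T_\ell J(C)$ in $\bigoplus_s(T_\ell E_s\otimes\Q_\ell)^{n_s}$ is stable under $G_k$, and hence under $mR_\ell$. This holds for all $\ell$, so $mR\Lambda\subseteq\Lambda$ and Theorem~\ref{thm:complex} applies.
\end{proof}

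We will use the following two standard facts. Let $F$ be a number field over which the $E_s$ and all their endomorphisms are defined.

\subsection{Open image}\label{ss:open}
By theorems of Serre and Ribet \cite{Ser72,Rib75}, combined with Faltings' isogeny theorem \cite{Fal83}, the image of $G_F$ acting on the torsion of the non-CM curves $E_s$ is open in the subgroup of $\prod\GL_2(\widehat\Z)$ where all determinants agree. The action on the torsion of the CM curves is abelian. Thus the closed commutator subgroup of $G_F$ acts trivially on the latter, and through an open subgroup of $\prod\SL_2(\widehat\Z)$ on the former. The same holds for every later term of the closed derived series, because an open subgroup of $\SL_2(\widehat\Z)$ has open closed commutator subgroup.

\subsection{Conjugating a CM character}\label{ss:cm}
Suppose that $E_s$ has CM by $K_s\subset\Qbar$, where the endomorphisms are normalized by their action on differentials. Then $G_F$ acts on $T_\ell E_s$ through a character $\rho_s\colon G_F\to(K_s\otimes\Q_\ell)^\times$. The finitely many Galois conjugates of $E_s$ are isogenous to $E_s$ over $\Qbar$. After enlarging $F$, we may assume that it is Galois over $\Q$ and that they are isogenous to $E_s$ over $F$. Transport of structure then gives
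\begin{equation}\label{eq:conj}
\rho_s(\sigma\nu\sigma^{-1})=\sigma(\rho_s(\nu))\qquad(\sigma\in G_\Q,\ \nu\in G_F),
\end{equation}
where $\sigma$ acts on $K_s\otimes\Q_\ell$ through $K_s$.

\subsection{Proof of Theorem~\ref{main}}
The hypothesis is unchanged if we replace $k$ by a finite extension that is Galois over $\Q$. We may therefore assume that the $E_s$ are pairwise non-isogenous over $\Qbar$, and that $k$ contains a field $F$ as above. Then $\cA_\ell\subseteq R_\ell$. By Lemma~\ref{lem:reduction}, it remains to prove the following.

\begin{proposition}
The index of $\cA_\ell$ in $R_\ell$ is finite for every $\ell$, and it equals $1$ for almost every $\ell$.
\end{proposition}

\begin{proof}
Write $E_s=\C/(\Z+\Z\tau)$. The curve $\C/(\Z+\Z n\tau)$ is a quotient of $E_s$ by a cyclic subgroup of order $n$, and $|j(n\tau)|\to\infty$ as $n\to\infty$. If $G_k$ acts on $E_s[n]$ by scalars, then $j(n\tau)\in k$. By isogeny-finiteness, this happens for only finitely many $n$. Thus:
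\begin{itemize}
\item[$(*)$] $G_k$ does not act by scalars on any $T_\ell E_s$, and for almost all $\ell$ it does not act by scalars on $E_s[\ell]$.
\end{itemize}

\emph{The non-CM factors.} Fix $s$ such that $E_s$ has no CM. Let $\Sigma$ be the group of elements in the $\ell$-adic image of $G_F$ that have determinant one on $T_\ell E_s$ and are trivial on the other Tate modules. By \S\ref{ss:open}, $\Sigma$ is open in $\SL_2(\Z_\ell)$, and is equal to it for almost all $\ell$.

Let $I$ be the intersection of $\cA_\ell$ with the factor $\End(T_\ell E_s)=M_2(\Z_\ell)$ of $R_\ell$. It is closed under multiplication. It is also stable under conjugation by $\Sigma$, because $G_k$ is normal in $G_F$. Choose $\nu$ in the image of $G_k$ whose $s$-th component $\nu_s$ is not scalar. For $x\in\Sigma$, the commutator $[\nu,x]$ lies in the image of $G_k$ and is trivial on the other factors, so $[\nu,x]-1\in I$.

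If all these elements of $I$ were scalar, then $[\nu_s,x]=\pm1$ for all $x\in\Sigma$, and $\nu_s$ would commute with all squares in $\Sigma$. This is impossible, since these squares span $M_2(\Q_\ell)$. So $I\otimes\Q_\ell$ contains a non-scalar matrix. Under conjugation by $\Sigma$, the space $M_2(\Q_\ell)$ is the sum of the scalars and the irreducible module of traceless matrices. Therefore $I\otimes\Q_\ell$ contains the traceless matrices, and hence all of $M_2(\Q_\ell)$.

For almost all $\ell$, we can choose $\nu_s$ non-scalar modulo $\ell$ by $(*)$. The same argument then shows that $I$ surjects onto $M_2(\F_\ell)$, so $I=M_2(\Z_\ell)$ by Nakayama's lemma.

\emph{The CM factors.} It now suffices to prove the proposition for the projection of $\cA_\ell$ to the product of the commutative factors of $R_\ell$. Each CM curve $E_s$ gives two characters $\chi_s,\chi_s'\colon G_k\to\Qbar_\ell^\times$, obtained from $\rho_s$ through the two embeddings of $K_s$. Distinct characters are linearly independent. So it is enough to show that all these characters are pairwise distinct, and that for almost all $\ell$ their reductions $G_k\to\overline{\F}_\ell^\times$ are pairwise distinct.

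For the pair $\chi_s,\chi_s'$, this is $(*)$. Let $E_t$ be another CM curve. Since it is not isogenous to $E_s$, we have $K_t\neq K_s$, and there is $\sigma\in G_\Q$ that is trivial on $K_s$ and non-trivial on $K_t$. Conjugation by $\sigma$ preserves $G_k$. By \eqref{eq:conj}, it fixes $\chi_s$ and $\chi_s'$ and interchanges $\chi_t$ and $\chi_t'$. So if one of $\chi_s,\chi_s'$ were equal to one of $\chi_t,\chi_t'$, it would be equal to both, contradicting $(*)$. The same reasoning applies to the reductions.
\end{proof}

\section{Cyclotomic and totally real fields}\label{sec:fields}

Throughout this section, $c\in G_\Q$ denotes complex conjugation.

\subsection{Proof of Corollary~\ref{cor:fields}}
We check that each $E=E_s$ is isogeny-finite over $k$. It suffices to consider finite extensions of the form $k'=kF$, where $F$ is a Galois number field over which $E$ and its endomorphisms are defined. For $\sigma\in G_F$, the commutator $[\sigma,c]$ fixes $F$, $\Qab$ and $\Qtr$. Hence, in cases (a) and (b), there is $e\geq1$ such that
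\begin{equation}\label{eq:comm}
[\sigma,c]^e\in G_{k'}\qquad\text{for all }\sigma\in G_F.
\end{equation}

Suppose that $E$ has CM by $K$, so that we are in case (a) or (b). Assume that $k'$ contains the $j$-invariant of a curve with CM by the order $\OO_f\subset K$ of conductor $f$. Then $k'$ contains the ring class field of $\OO_f$. The Galois group of this field over $K$ is $\Pic(\OO_f)$, and $c$ acts on it by inversion. By \eqref{eq:comm}, a subgroup of $\Pic(\OO_f)$ of index at most $[F:K]$ is killed by $2e$. On the other hand, $\Pic(\OO_f)$ contains $(\OO_K/f)^\times/(\Z/f)^\times\OO_K^\times$, whose exponent tends to infinity with $f$. So $f$ is bounded, and this leaves finitely many $j$-invariants.

Suppose that $E$ has no CM, and put $T=H_1(E,\Z)$. We claim that the image of $G_{k'}$ in $\GL(T\otimes\widehat\Z)$ contains two non-trivial unipotent elements of $\SL(T)$ with different fixed lines.
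\begin{itemize}
\item In case (a), $G_{k'}$ contains all $e$-th powers in the closed commutator subgroup of $G_F$, where $e$ is the exponent of $\Gal(k/\Qab)$. The claim follows from \S\ref{ss:open}.
\item In case (b), $c$ acts on $T$ with eigenvalues $1$ and $-1$. By \S\ref{ss:open}, for each of its eigenlines there is $\sigma\in G_F$ that acts as a non-trivial unipotent $x\in\SL(T)$ fixing that line. Then $[\sigma,c]\in G_{k'}$ acts as $x^2$.
\item In case (c), $G_{k'}$ contains a term of the closed derived series of $G_F$, and we use \S\ref{ss:open} again.
\end{itemize}
Two such unipotent elements generate a ring that contains $M\End(T)$ for some $M\geq1$. Hence the order of any $G_{k'}$-stable finite cyclic subgroup $Z\subset E$ divides $M$. Distinct cyclic subgroups have non-isomorphic quotients, because $\End(E)=\Z$. So $j(E/Z)\in k'$ forces $Z$ to be $G_{k'}$-stable, and $E$ is isogeny-finite.

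For the last assertion, let $E'$ be an elliptic curve over $k$ that is isogenous to $E_s$ over $\Qbar$. The group $G_k$ acts on the homomorphisms $E_s\to E'$ through a group isomorphic to a finite subgroup of $\GL_2(\Z)$. Such groups are metabelian and have exponent dividing $12$. The compositum of all Galois extensions of $k$ with such a Galois group is Galois over $\Q$, and it is again of type (a) or (c), respectively. Over this field every $E'$ is isogenous to one of the $E_s$, and we apply what we have just proved.\qed

\subsection{Proof of Theorem~\ref{uniform}}
Every conjugate of $c$ in $G_\Q$ fixes the totally real field $k$. Let $\mathcal B_\ell\subseteq\cA_\ell$ be the $\Z_\ell$-algebra generated by these conjugates acting on $T_\ell E$. Only finitely many orders occur as endomorphism rings of elliptic curves with rational $j$-invariant, so $\Delta(E)$ is bounded. By Lemma~\ref{lem:reduction}, it suffices to find an integer $m\geq1$, independent of $E$, such that $mR_\ell\subseteq\mathcal B_\ell$ for all $\ell$.

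Suppose that $E$ has no CM. We use two uniformity theorems for such curves over $\Q$:
\begin{itemize}
\item There is an absolute constant $\ell_0\geq2$ such that, for $\ell>\ell_0$, the image of $G_\Q$ in $\GL(E[\ell])$ lies neither in a Borel subgroup (Mazur \cite{Maz78}) nor in the normalizer of a split Cartan subgroup (Bilu--Parent \cite{BP11}).
\item For each $\ell$ there is $n\geq1$, independent of $E$, such that the image of $G_\Q$ in $\GL(T_\ell E)$ contains $1+\ell^nM_2(\Z_\ell)$ (Arai \cite{Ara08}).
\end{itemize}

Let $\ell>\ell_0$. If $\mathcal B_\ell\neq M_2(\Z_\ell)$, then by Nakayama's lemma and Burnside's theorem the conjugates of $c$ have a common eigenline in $E[\ell]\otimes\overline{\F}_\ell$. The common eigenlines are permuted by $G_\Q$, and they are among the two eigenlines of $c$, both of which are defined over $\F_\ell$. This contradicts the first theorem, so $\mathcal B_\ell=M_2(\Z_\ell)$.

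Let $\ell\leq\ell_0$. For $x\in M_2(\Z_\ell)$, put $y=\ell^n(1\pm c)x(1\mp c)$. Then $y^2=0$, and
\[
(1+y)\,c\,(1+y)^{-1}=c\mp2y.
\]
By the second theorem, this is the image of a conjugate of $c$, so $2y\in\mathcal B_\ell$. Also, $(1\pm c)x(1\pm c)$ is a $\Z_\ell$-multiple of the rank one matrix $1\pm c$, so it lies in $\mathcal B_\ell$. The four products obtained from the possible choices of signs add up to $4x$. Hence $8\ell^nM_2(\Z_\ell)\subseteq\mathcal B_\ell$, which completes the non-CM case.

Suppose finally that $E$ has CM by an order $\OO\subset K$, and put $\OO_\ell=\OO\otimes\Z_\ell$. By the theory of complex multiplication (see \cite{BC20}), the group $\OO_\ell^\times$ is generated by $\OO^\times$ and the image of $G_K$. So for every $u\in\OO_\ell^\times$, some $\sigma\in G_K$ acts as $u^{12}$. Then $[\sigma,c]$, which is a product of two conjugates of $c$, acts as $w=(u/\bar u)^{12}$.

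The algebra generated by these elements $w$ depends only on $\OO$ and $\ell$. It has finite index in $\OO_\ell$, because we can choose $w\notin\Z_\ell$. For large $\ell$, choose $u$ such that $u/\bar u$ generates the group of norm one elements of $\OO/\ell$, which is cyclic of order $\ell\pm1>24$. Then $w-\bar w=w-w^{-1}$ is a unit, so $\Z_\ell[w]=\OO_\ell$. As there are finitely many orders $\OO$, the theorem follows.\qed

\end{document}
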